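\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{cor}[Proposition]{Corollary}
\newtheorem{Problem}[Proposition]{Problem}
\newtheorem{Conjecture}[Proposition]{Conjecture}
\numberwithin{equation}{section}\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\ov}{\overline}
\begin{document}
\title[Sharp embedding theorems for real flows]{Dynamical dimension and sharp\\embedding theorems for real flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05; 54F45.}
\keywords{Mean dimension, dynamical dimension, real flow, equivariant embedding, band-limited function}

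\begin{abstract}
We introduce a dimension for $\R$-flows and prove that every aperiodic flow of dimension less than $a$ embeds in the shift on $\{f\in C(\R,[-1,1]):\supp\hat f\subset[-a,a]\}$. The constant is optimal, and an aperiodic flow embeds in one of these spaces if and only if its dimension is finite. For flows with the marker property, such as aperiodic minimal flows, mean dimension may be used instead. This removes the solenoid factor from the embedding theorem of Gutman and Jin. We also show that their embedding conjecture fails for an analytic flow on the $3$-sphere, and we prove a corrected form of it for all finite-dimensional flows.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Mean dimension, due to Gromov \cite{Gro} and to Lindenstrauss and Weiss \cite{LW}, counts the parameters per unit time of a dynamical system. One of its main uses is to decide which $\Z$-actions embed in the shift on $([0,1]^D)^\Z$. After work of Lindenstrauss \cite{L}, mean dimension less than $D/2$ was shown to suffice for minimal systems \cite{GT} and for systems with the marker property \cite{GQT}. The constant is optimal \cite{LT}. Aperiodicity cannot replace the marker property, by an example of Dranishnikov and Levin \cite{DL}. Meyerovitch \cite{Mey} then defined a dynamical dimension which detects this example, and Shi \cite{S3} proved that every $\Z$-action of dynamical dimension less than $D/2$ embeds.

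Less is known for flows. Here the targets are the unit balls $B_1(V[a,b])$ and $B_1(V^\R[-a,a])$ of complex and real band-limited functions. Gutman and Jin \cite[Theorem 5.1]{GJ} embedded in $B_1(V[a,b])$ every flow of mean dimension less than $b-a$ which extends a certain solenoid, and they proposed a general conjecture. Shi \cite{S1} extended the real-valued form of their theorem to mapping tori over $\Z$-actions with the marker property. To our knowledge these are the best previous results. Both require a circle factor, so they say nothing about weakly mixing flows. The band-limited constructions of \cite{GT,GQT,GW} commute only with integer translations.

In this paper a {\bf flow} $(X,\R)$ is a continuous action $(T_t)_{t\in\R}$ on a compact metric space $(X,d)$, and embeddings are equivariant. We write $p(x)\in[0,\infty]$ for the least period of $x$, which is $0$ at a fixed point and $\infty$ at a non-periodic point. Put $\per(X)=\inf p$. The flow is {\bf aperiodic} if $\per(X)=\infty$. We define an invariant $\dim(X,\R)$ and prove the following.
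\begin{enumerate}
\item If $\dim(X,\R)+11/\per(X)<a$, then $(X,\R)$ embeds in $B_1(V^\R[-a,a])$. For aperiodic flows the condition is just $\dim(X,\R)<a$. Its constant is optimal, and finiteness of $\dim(X,\R)$ is necessary.
\item The theorem of Gutman and Jin, complex and real, holds for all flows with the marker property.
\item Their conjecture is false, even in dimension three. It becomes true for finite-dimensional flows once the hypothesis on periodic points is replaced by $\dim\{p\le r\}<ar$ for all $r>0$.
\end{enumerate}
We do not settle the case of infinite-dimensional flows with short periodic orbits, nor the optimal constant for complex bands without the marker property. See Problem \ref{prob}.

The proof of (1) and (2) codes an orbit by a sparse train of impulses and passes it through a band-pass filter. A linear map that is injective on sparse signals is also central in \cite{S3}. In our setting the positions of the impulses must carry information as well. We round their weights and spacings to a lattice, except at rare times, and then perturb them by a function of very small bandwidth. If two orbits get the same code, the difference of the two perturbations has too many zeros.

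Section \ref{sec:dim} defines the invariant. Section \ref{sec:conj} discusses the conjecture and the obstructions to embedding. Section \ref{sec:emb} states the main theorems and reduces them to a key proposition, which is proved in Section \ref{sec:key}. Section \ref{sec:fin} treats finite-dimensional flows.

\section{Dynamical dimension for real flows}\label{sec:dim}
For a function $f$ on a subset of $X$ we write $f_x(t)=f(T_tx)$. A {\bf visit} of $x$ to a set $S$ is a time $t$ with $T_tx\in S$, and $\#_S(x,I)$ is the number of visits in the interval $I$. The set $S$ is {\bf $R$-dense} if every $x$ has a visit in every open interval of length $R$. In estimates of counts, $O(1)$ is uniform in $x$ and $I$.

A {\bf section} with {\bf gap} $\xi>0$ is a compact set $S$ with $S\cap T_tS=\emptyset$ for $0<|t|\le\xi$. A finite disjoint union of sections is a section. For a function $g$ on $S$, we denote by $\sum_Ig_x$ the sum of $g_x(t)$ over the visits $t\in I$.

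A {\bf transversal} is a set $\Sigma$ such that $\ov\Sigma$ is a section and $T_{(-\epsilon,\epsilon)}\Sigma$ is open for every $\epsilon>0$. For small $\epsilon$ the flow then identifies $(-\epsilon,\epsilon)\times\Sigma$ with an open subset of $X$. Hence $\Sigma$ is open in $\ov\Sigma$, open subsets of $\Sigma$ are transversals, and $x\mapsto\sum_\R\kappa\,w_x$ is continuous for $w\in C_c(\Sigma)$ and $\kappa\in C_c(\R)$. Every non-fixed point lies on a transversal \cite{W}: take a small piece of a level set of a function $\int_0^s\phi\circ T_t\,dt$ whose derivative along the flow is nonzero at that point.

\begin{Lemma}\label{lem:trans}
Suppose that there are no fixed points. For every section $S$ and $\epsilon>0$ there is a transversal $\Sigma$ with $\ov\Sigma\cap S=\emptyset$ which contains a compact $\epsilon$-dense set.
\end{Lemma}
\begin{proof}
Cover $X$ by finitely many sets $T_{(-\epsilon/4,\epsilon/4)}K_i$, with $K_i$ compact in a transversal $\Sigma_i$, and treat them in turn. Let $S'$ be the section formed by $S$ and the closures of the pieces already chosen. Every small nonzero time moves a given point off $S'$. So $K_i$ is covered by finitely many open sets $W_l\Subset\Sigma_i$ with $T_{s_l}\ov{W_l}\cap S'=\emptyset$, where the $s_l$ are distinct, small, and less than $\epsilon/4$ in modulus. Add the pieces $T_{s_l}W_l$, whose closures are disjoint. The union of all the pieces is $\Sigma$. Shrinking the covers $\{W_l\}$ gives the compact set.
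\end{proof}

The {\bf frequency} of sections $H_1,\dots,H_m$ is
$$\fr(H_1,\dots,H_m)=\lim_{L\to\infty}\frac1L\max_{x\in X}\sum_{i}\#_{H_i}(x,[0,L]).$$
By subadditivity the limit is an infimum. If it is less than $D$, then $\sum_i\#_{H_i}(x,I)\le D|I|+O(1)$. Moreover it remains less than $D$ when each $H_i$ is replaced by a small compact neighbourhood in a given section containing $H_i$. To see this, fix one suitable $L$ and use compactness, noting that visits to a section are uniformly separated.

A {\bf triple} $(S,A,B)$ consists of a section $S$ and disjoint closed sets $A,B\subset S$. A {\bf partition} for it is a closed set $H\subset S$ such that $S\setminus H$ is the disjoint union of relatively open sets $O\supset A$ and $O'\supset B$. We define the {\bf dynamical dimension} of the flow by
$$\dim(X,\R)=\sup\ \inf\ \fr(H_1,\dots,H_m).$$
The supremum is over all finite families of triples, and the infimum is over all choices of partitions $H_i$ for them. This is modelled on Meyerovitch's invariant \cite{Mey} and on the Eilenberg--Otto description of covering dimension by partitions. It may also be viewed as a quantitative version of Burguet's small flow boundary property \cite{Bur}.

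We say that a flow has the {\bf marker property} if for every $N$ there is an open set $U$, meeting every orbit, with $U\cap T_tU=\emptyset$ for $1\le|t|\le N$. Such flows are aperiodic. The property holds for aperiodic minimal flows (take a small neighbourhood of a point) and for mapping tori over $\Z$-actions with the marker property. It passes to extensions, so all flows treated in \cite{GJ,S1} have it.

For $N\ge2$ the visits to such a set $U$ form clusters of diameter at most $1$, at mutual distance at least $N$. Choose a continuous $\phi\ge0$ with $\supp\phi\subset U$ which is positive somewhere on every orbit. Following the idea of the level functions in \cite{L}, put
\begin{equation}\label{eq:level}
\ell(x)=\int_{-\infty}^0\exp\Big(-\int_s^0\phi_x(t)\,dt\Big)ds .
\end{equation}
By compactness the integrand decays exponentially and uniformly, so $\ell$ is continuous. Since $\ell_x'=1-\phi_x\ell_x$, it grows at unit speed wherever $\phi=0$.

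Recall from \cite{GJ} that $\mdim(X,\R)=\lim_{\epsilon\to0}\lim_{L\to\infty}\mathrm{Widim}_\epsilon(X,d_L)/L$, where $d_L(x,y)=\max_{0\le t\le L}d(T_tx,T_ty)$.

\begin{Proposition}\label{prop:marker}
A flow with the marker property satisfies $\dim(X,\R)\le\mdim(X,\R)$.
\end{Proposition}
\begin{proof}
Fix triples $(S_i,A_i,B_i)$, $1\le i\le m$, and $\chi_i\in C(X)$ equal to $1$ on $A_i$ and to $-1$ on $B_i$. Take a common gap $\xi$ so small that $|\chi_i\circ T_t-\chi_i|<1/4$ for $|t|\le\xi$. Take $\epsilon$ so small that $d(x,y)<\epsilon$ implies $|\chi_i(x)-\chi_i(y)|<1/4$, and that $d(S_i,T_tS_i)>\epsilon$ for $\xi/2\le|t|\le\xi$.

Let $L>2$ and $W=\mathrm{Widim}_\epsilon(X,d_L)$. There is a finite open cover of multiplicity at most $W+1$ by sets $V$ whose closures have $d_L$-diameter less than $\epsilon$. Let $(\psi_V)$ be a subordinate partition of unity. No two elements of $\{t\in[0,L]:T_t\ov V\cap S_i\ne\emptyset\}$ are at a distance in $[\xi/2,\xi]$. So this set splits into finitely many classes $J$ of diameter at most $\xi/2$, at mutual distance at least $\xi$. A point $x\in\ov V$ has at most one visit $t\in J$ to $S_i$. The corresponding values $\chi_i(T_tx)$, for all such $x$, differ by less than $1/2$. Choose algebraically independent numbers $c_{V,i,J}$, each at distance less than $1$ from all these values.

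For $t\in[0,L]$ and $T_tx\in S_i$ put
$$\hat\chi_i(x,t)=\sum_V\psi_V(x)\,c_{V,i,J},\qquad\text{where }J\ni t.$$
This function is continuous, positive if $T_tx\in A_i$, and negative if $T_tx\in B_i$. For fixed $x$ it vanishes for at most $W$ pairs $(i,t)$. Otherwise a square matrix with distinct algebraically independent entries would annihilate the vector of nonzero values $\psi_V(x)$.

Now take $U$ and $\ell$ as above, and let $t(z)\in[0,L)$ be the remainder of $\ell(z)$ modulo $L$. Let $\sigma:[0,L]\to[0,1]$ be continuous, zero at the endpoints and one on $[1,L-1]$. The function
$$g_i(z)=\sigma(t(z))\,\hat\chi_i(T_{-t(z)}z,t(z))+\big(1-\sigma(t(z))\big)\chi_i(z)$$
is continuous on $S_i$, and $H_i=g_i^{-1}(0)$ is a partition for the $i$-th triple.

An orbit segment avoiding $U$ is cut into blocks on which $T_{-t(z)}z$ is constant. All of them but the first and the last have length $L$. A block contains at most $W+C$ visits to $H_1,\dots,H_m$ in total, where $C=2m(1+1/\xi)$. The convex hull of a cluster contains at most $C$. Hence
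$$\fr(H_1,\dots,H_m)\le\frac{W+C}L+\frac{2W+3C}N.$$
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{The embedding conjecture}\label{sec:conj}
We use the Fourier transform $\hat f(\omega)=\int e^{-2\pi it\omega}f(t)dt$, extended to tempered distributions. Let $V[a,b]$ consist of the bounded continuous $f:\R\to\mathbb C$ with $\supp\hat f\subset[a,b]$, and let $V^\R[-a,a]$ consist of the real-valued members of $V[-a,a]$. The unit ball $B_1(V)$ of such a space $V$ is a flow under translation, with the topology of locally uniform convergence. A flow embeds in $B_1(V)$ exactly when there is a continuous $f$ on $X$ for which $x\mapsto f_x$ is an injection into $V$.

\begin{Lemma}\label{lem:jensen}
A nonzero $h\in V[-\gamma,\gamma]$ has at most $11\gamma L+C_h$ zeros in $[-L,L]$.
\end{Lemma}
\begin{proof}
The function $h$ is entire and $|h(z)|\le\|h\|_\infty e^{2\pi\gamma|\mathrm{Im}\,z|}$. Jensen's formula on the disc of radius $eL$ gives the bound $4e\gamma L+C_h$.
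\end{proof}

Put $P_r=\{x:T_rx=x\}$. The following is \cite[Conjecture 4.3]{GJ}.

\begin{Conjecture}[Gutman--Jin]\label{conj}
If $\mdim(X,\R)<a$ and $\dim P_r<\lfloor ar\rfloor+\frac12$ for all $r>0$, then $(X,\R)$ embeds in $B_1(V^\R[-a,a])$.
\end{Conjecture}

The conjecture fails for two unrelated reasons. The first is that periods can vary continuously.

\begin{Proposition}\label{prop:hopf}
For every $a>0$, Conjecture \ref{conj} fails for a real-analytic flow on $S^3$.
\end{Proposition}
\begin{proof}
On $S^3\subset\mathbb C^2$ let $p(z)$ be a nonconstant affine function of $|z_1|^2$ with values in $(2/a,3/a)$, and put $T_tz=e^{2\pi it/p(z)}z$. The mean dimension is zero. The set $P_r$ is empty for $r\le2/a$, and it is always a finite union of tori and circles. So the hypotheses of the conjecture hold.

Let $f\in C(S^3)$ satisfy $f_z\in V^\R[-a,a]$ for all $z$. Then $f_z$ is a real trigonometric polynomial of period $p(z)$ and degree at most $2$. Its first Fourier coefficient $\int_0^1f(e^{2\pi is}z)e^{-2\pi is}ds$ is a continuous odd map $S^3\to\mathbb C$. By the Borsuk--Ulam theorem it vanishes at some $z$. Then $f_z$ has period $p(z)/2$, that is, $f_z=f_{-z}$.
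\end{proof}

The second reason, and the optimality of our constants, come directly from known $\Z$-actions.

\begin{Proposition}\label{prop:sharp}
\begin{enumerate}
\item Some aperiodic flow of mean dimension zero embeds in no $B_1(V[a,b])$.
\item For every $c>b-a$, some aperiodic minimal flow of mean dimension $c$ does not embed in $B_1(V[a,b])$. The same holds for $c>a$ and $B_1(V^\R[-a,a])$.
\end{enumerate}
\end{Proposition}
\begin{proof}
If $D>b-a$ is an integer, a function in $V[a,b]$ is determined by its values on $D^{-1}\Z$ \cite[Lemma 2.4]{GT}. So if the mapping torus over a $\Z$-action embeds in $B_1(V[a,b])$, the action embeds in $([0,1]^{2D})^\Z$. If it embeds in $B_1(V^\R[-a,a])$ with $2a<D$, the action embeds in $([0,1]^D)^\Z$.

For (1), take the free isometric $\Z$-action of \cite[Theorem A]{DL}, which embeds in no cubical shift. Its mapping torus has mean dimension zero by \cite[Proposition 3.3]{GJ}.

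For (2), by \cite[Theorem 1.3]{LT} there is for each $D$ a minimal $\Z$-action of mean dimension $D/2$ which does not embed in $([0,1]^D)^\Z$. Its mapping torus is minimal and has the same mean dimension \cite[Proposition 3.6]{GJ}. Take $D=2$, respectively $D=1$, and rescale time.
\end{proof}

Finiteness of the dynamical dimension is a necessary condition.

\begin{Proposition}\label{prop:finite}
If a flow without fixed points embeds in $B_1(V^\R[-a,a])$, then $\dim(X,\R)<\infty$.
\end{Proposition}
\begin{proof}
Let $x\mapsto f_x$ be the embedding and let $\epsilon<1/(11a)$. By Lemma \ref{lem:trans} there are a transversal $\Sigma$ and a compact $K\subset\Sigma$ whose relative interior is $\epsilon$-dense. By compactness there are finitely many open sets $W_l\Subset\Sigma$, continuous $\tau_l:\ov{W_l}\to(0,\epsilon)$ and $g_l\in C_c(W_l,[0,1])$ with these properties:
\begin{itemize}
\item $h_l(z)=T_{\tau_l(z)}z$ lies in $\Sigma$, and the oscillation of $\tau_l$ is less than the gap of $\ov\Sigma$;
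\item each $z\in K$ has an index $l$ with $g_l(z)=1$ and $h_l(z)\in K$.
\end{itemize}
Call a level set of one of the functions $g_l$, $\tau_l$, $f|_{\ov\Sigma}$ a level. If there are $q$ such functions, any finitely many levels taken at distinct values have frequency at most $q\fr(\ov\Sigma)$.

Given $z_0\in K$, choose indices $l_j$ with $g_{l_j}(z_j)=1$ and $z_{j+1}=h_{l_j}(z_j)\in K$. Let $E$ be the set of $y_0\in\Sigma$ such that, recursively for $0\le j\le n$ and with $y_{j+1}=h_{l_j}(y_j)$,
$$g_{l_j}(y_j)\ge c_j,\qquad\tau_{l_j}(y_j)\in I_j,\qquad f(y_j)\in I_j'.$$
Here $c_j\in(1/2,1)$, and $I_j,I_j'$ are closed intervals of length less than $1/n$ containing $\tau_{l_j}(z_j)$ and $f(z_j)$ in their interiors. We call the $c_j$ and the endpoints of the intervals thresholds.

The set $E$ is a compact neighbourhood of $z_0$ in $\Sigma$. It shrinks to $z_0$ as $n\to\infty$, uniformly in the thresholds. Indeed, for a limit point $y$, the function $f_y-f_{z_0}$ has at least $L/\epsilon-1$ zeros in $[0,L]$ for every $L$, so $y=z_0$ by Lemma \ref{lem:jensen}. The boundary of $E$ is covered by the sets on which one of the thresholds is attained. A composition of maps $h_l$ carries each such set into the corresponding level. This composition moves visits injectively and by a bounded amount.

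Now let $(S,A,B)$ be a triple and $z\in A$. Take a compact neighbourhood $Q$ of $z$ in $S\setminus B$ and a map $\pi(y)=T_{\tau(y)}y$ from $Q$ to $\Sigma$ with $\pi(z)\in K$, where $\tau$ is continuous and oscillates by less than the gap of $S$. Then $\pi$ is injective. For a small $E$ around $\pi(z)$, the set $\pi^{-1}E$ is a closed neighbourhood of $z$ in $S$ with boundary in $\pi^{-1}(\partial E)$. The interiors of finitely many such sets cover $A$, and the boundary of their union is a partition.

Do this for any finite family of triples. By enlarging the sets $E$ slightly we make all thresholds distinct. The resulting partitions have frequency at most $q\fr(\ov\Sigma)$.
\end{proof}

\section{An embedding theorem}\label{sec:emb}
Our main results are the following. We read $11/\infty$ as $0$ and $11/0$ as $\infty$.

\begin{Theorem}\label{thm:main}
If $\dim(X,\R)+11/\per(X)<a$, then $(X,\R)$ embeds in $B_1(V^\R[-a,a])$. In particular, every aperiodic flow with $\dim(X,\R)<a$ does.
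\end{Theorem}

\begin{Theorem}\label{thm:marker}
If $(X,\R)$ has the marker property and $\mdim(X,\R)<b-a$, then it embeds in $B_1(V[a,b])$.
\end{Theorem}

Theorem \ref{thm:main} and Propositions \ref{prop:marker} and \ref{prop:finite} give at once:

\begin{cor}
Conjecture \ref{conj} holds for flows with the marker property, and so for all extensions of aperiodic minimal flows. An aperiodic flow embeds in $B_1(V^\R[-a,a])$ for some $a$ if and only if $\dim(X,\R)<\infty$.
\end{cor}

By Propositions \ref{prop:sharp} and \ref{prop:marker}, the bounds $a$ and $b-a$ cannot be increased, even for minimal flows. The marker property cannot be weakened to aperiodicity in Theorem \ref{thm:marker}. We have not optimized the number $11$. Some term of this order is needed, since a circle of period less than $1/a$ has dynamical dimension zero and does not embed.

We prove both theorems together. Fix a band $[a,b]$ and put $\rho=(b-a)/2$. For Theorem \ref{thm:main} the band is $[-a,a]$ and $\rho=a$. Choose $k$ such that $\hat k$ is smooth, positive on the interior of the band and zero elsewhere. For a symmetric band take $\hat k$ even, so that $k$ is real on $\R$. The function $k$ is entire, and it decreases rapidly, together with its derivatives, in horizontal strips.

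A {\bf train} $\nu=(\Sigma,w,\alpha,\beta)$ consists of a transversal $\Sigma$, a function $0\le w\in C_c(\Sigma)$ and continuous functions $\alpha,\beta:\ov\Sigma\to(-1,1)$. It is {\bf real} if $\alpha=\beta=0$. It determines atomic measures on $\mathbb C$ and a continuous function on $X$ by
$$\nu_x=\sum_{t:\,T_tx\in\Sigma}w_x(t)e^{i\alpha_x(t)}\,\delta_{t+i\beta_x(t)},\qquad f^\nu(x)=\int k(-z)\,d\nu_x(z).$$
Then $f^\nu_x(s)=\int k(s-z)\,d\nu_x(z)$ belongs to $V[a,b]$. It is real-valued if $\nu$ is real and the band is symmetric.

Fix $\rho_0\ge0$. We call $\nu$ {\bf admissible} if $\fr(\supp w)<\rho$ and, for some $c>0$,
\begin{equation}\label{eq:adm}
\#_{\{w\ge c\}}(x,I)\ge\rho_0|I|-O(1).
\end{equation}
Let $\mathcal G_N$ be the space of $G\in C(X,\R)$ with $G_x\in V[-1/N,1/N]$ for all $x$. For such $G$ the derivative $G'(x)=G_x'(0)$ is continuous on $X$. The key step is:

\begin{Proposition}\label{prop:key}
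Suppose that $\per(X)>N$ and $\dim(X,\R)+11/N<\rho+\rho_0$. For every admissible $\nu$, every $G\in\mathcal G_N$ and every $\delta>0$, there is an admissible $\nu'$ such that $\|f^{\nu'}-f^\nu\|_\infty<\delta$ and
$$\nu'_x=\nu'_y\ \Longrightarrow\ G'(x)=G'(y).$$
If $\rho_0=0$ and $\nu$ is real, then $\nu'$ can be taken real.
\end{Proposition}

We prove this in the next section. Two auxiliary results are needed to apply it. The first is a uniqueness statement of Beurling's type \cite{Beu}; similar products are used in \cite{GT,GJ}.

\begin{Lemma}\label{lem:unique}
If $\nu$ is admissible and $f^\nu_x=f^\nu_y$, then $\nu_x=\nu_y$.
\end{Lemma}
\begin{proof}
The measure $\mu=\nu_x-\nu_y$ has bounded masses on a set $\Lambda\subset\{|\mathrm{Im}\,z|<1\}$. For some $\rho'<b-a$, at most $\rho'|I|+O(1)$ points of $\Lambda$ have real part in $I$. After rescaling we may assume that $\rho'<1<b-a$ and that $\Lambda$ lies in a horizontal strip. Every $\varphi$ with $\hat\varphi\in C_c^\infty(-b,-a)$ has the form $\varphi(z)=\int g(s)k(s-z)ds$ with $g$ a Schwartz function. Hence $\int\varphi\,d\mu=0$ for all such $\varphi$.

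By Hall's marriage theorem, $\Lambda$ injects into $\Z$ with bounded displacement. Adding the unused integers, we obtain a sequence $(\lambda_n)_{n\in\Z}$ containing $\Lambda$ with $|\lambda_n-n|\le B$. Put
$$\Phi(z)=\sin(\pi z)\prod_{|n|\le2B}\frac{z-\lambda_n}{z-n}\prod_{|n|>2B}\frac{1-z/\lambda_n}{1-z/n}.$$
A factor of the last product differs from $1$ by at most $2B|z|/(|n|\,|n-z|)$. The sum of these bounds is $O(\log(2+|z|))$ when $\mathrm{dist}(z,\Z)\ge1/4$. So $\Phi$ is entire and its zeros are the $\lambda_n$. By the maximum principle, $|\Phi(z)|\le C(1+|z|)^Ce^{\pi|\mathrm{Im}\,z|}$ everywhere.

Let $\lambda\in\Lambda$ be a zero of order $m$. Take $\psi$ with $\psi(0)=1$ and $\hat\psi$ smooth and supported near $0$, and put
$$\varphi(z)=\Phi(z)(z-\lambda)^{-m}\psi(z-\lambda)e^{-\pi i(a+b)z}.$$
By the Paley--Wiener theorem, $\hat\varphi\in C_c^\infty(-b,-a)$. This function vanishes on $\Lambda\setminus\{\lambda\}$ but not at $\lambda$. Hence $\mu(\{\lambda\})=0$.
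\end{proof}

\begin{Lemma}\label{lem:narrow}
If $\per(X)>N$ and $x\ne y$, then $G'(x)\ne G'(y)$ for some $G\in\mathcal G_N$.
\end{Lemma}
\begin{proof}
Choose $\omega\in(0,1/N)$ such that $\omega=1/p(x)$ if $x$ is periodic, and $\omega s\notin\Z$ if $y=T_sx$. Take $\psi$ with $\hat\psi\in C_c^\infty(0,1/N)$ and $\hat\psi(\omega)=1$. Its Schwartz primitive has the same spectrum. So for $\phi\in C(X)$, the real and imaginary parts of $z\mapsto\int\psi\phi_z$ are derivatives of members of $\mathcal G_N$.

If the lemma fails, then $\int\psi\phi_x=\int\psi\phi_y$ for all continuous $\phi$, and hence for all bounded Borel $\phi$. Take $\phi(T_tx)=e^{-2\pi i\omega t}$, and $\phi=0$ off the orbit of $x$. The left side is $1$, while the right side is $0$ or $e^{-2\pi i\omega s}\ne1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:marker} assuming Proposition \ref{prop:key}]
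For Theorem \ref{thm:main}, take $\rho_0=0$ and use only real trains. The empty train is admissible.

For Theorem \ref{thm:marker}, Proposition \ref{prop:marker} lets us choose $0\le\rho_0<\rho_1<\rho$ with $\dim(X,\R)<\rho+\rho_0$. We need one admissible train. Take $U,\phi,\ell$ as in \eqref{eq:level}, with a large marker parameter $N'$. The set
$$\Sigma=\{z:\ell(z)\in\rho_1^{-1}\Z,\ T_{[-1,1]}z\cap\supp\phi=\emptyset\}$$
is a transversal, with a gap independent of $N'$. Let $w\in C_c(\Sigma,[0,1])$ equal $1$ on the compact set of $z\in\Sigma$ with $T_{[-1,1]}z\cap U=\emptyset$. Away from the clusters of visits to $U$, the visits to $\supp w$ and to $\{w=1\}$ form progressions of step $1/\rho_1$. So both counts are $\rho_1|I|+O(|I|/N')+O(1)$, and $(\Sigma,w,0,0)$ is admissible for large $N'$.

In both cases there is an $N$ satisfying the hypotheses of Proposition \ref{prop:key}. Let $\mathcal F$ be the uniform closure of the set of functions $f^\nu$ with $\nu$ admissible, and real in the first case. It is a nonempty complete metric space, and $f_x$ lies in the required band-limited space for all $f\in\mathcal F$.

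By Lemma \ref{lem:narrow}, $\{(x,y):x\ne y\}$ is a countable union of compact sets $E_j$, each having some $G_j\in\mathcal G_N$ with $G_j'(x)\ne G_j'(y)$ on $E_j$. The set of $f\in\mathcal F$ with $f_x\ne f_y$ for all $(x,y)\in E_j$ is open by compactness. It is dense by Proposition \ref{prop:key} and Lemma \ref{lem:unique}. Baire's theorem gives an $f\in\mathcal F$ for which $x\mapsto f_x$ is injective.
\end{proof}

\section{Perturbation of a train}\label{sec:key}
Throughout this section $\per(X)>N$ and $D>\dim(X,\R)$. We begin with a substitute for the marker property, adapted from Krieger's marker lemma \cite{Kri}. It is essential that $R$ is fixed before the partitions are chosen.

\begin{Lemma}\label{lem:sink}
Let $\Sigma$ be a transversal meeting every orbit. There are a number $R=R(\Sigma)$ and finitely many triples on $\ov\Sigma$ with the following property. For any partitions $H_1,\dots,H_m$ for these triples, there is a compact $R$-dense set $M\subset\Sigma$ with
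$$\#_M(x,I)\le|I|/N+1+\sum_i\#_{H_i}(x,I).$$
\end{Lemma}
\begin{proof}
By compactness, $\Sigma$ contains a compact $R_0$-dense set for some $R_0$. Cover it by compact sets $A_i\subset V_i\Subset\Sigma$, $1\le i\le m$, where $V_i$ is open in $\Sigma$ and $\ov{V_i}$ has gap $N$. The triples are $(\ov\Sigma,A_i,\ov\Sigma\setminus V_i)$. Given partitions $H_i$ with open sides $O_i\supset A_i$, put
$$M=\bigcup_i\Big((O_i\cup H_i)\setminus\bigcup_{j<i}T_{(-N,N)}O_j\Big).$$
This is a compact subset of $\Sigma$. A point of $O_i\setminus M$ is within time $N$ of some $O_j$ with $j<i$. So $M$ is $(R_0+2mN)$-dense. A point of $M\setminus\bigcup_iH_i$ lies in $O_i\setminus\bigcup_{j<i}T_{(-N,N)}O_j$ for some $i$. So distinct visits to this set are at least $N$ apart.
\end{proof}

\begin{Lemma}\label{lem:round}
Let $\Sigma_1,\Sigma_2$ be transversals meeting every orbit, let $\phi_1,\dots,\phi_m$ be continuous real functions on sections $S_1,\dots,S_m$, and let $\zeta>0$. There are continuous functions $\tilde\phi_i$ on $S_i$, compact sets $H_i\subset S_i$, and functions $v_j\in C_c(\Sigma_j,[0,1])$ with supports $M_j$, such that:
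\begin{enumerate}
\item $\zeta\lfloor\phi_i/\zeta\rfloor\le\tilde\phi_i\le\zeta\lceil\phi_i/\zeta\rceil$, and $\tilde\phi_i\in\zeta\Z$ outside $H_i$;
\item $\{v_j=1\}$ is $R(\Sigma_j)$-dense for $j=1,2$;
\item $\fr(H_1,\dots,H_m,M_1,M_2)<D+2/N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Take integers $n_0<n_1$ with $n_0\zeta\le\phi_i\le n_1\zeta$ for all $i$. Consider the triples $(S_i,\{\phi_i\ge(n+1)\zeta\},\{\phi_i\le n\zeta\})$ for $n_0\le n<n_1$, together with the triples of Lemma \ref{lem:sink} for $\Sigma_1$ and $\Sigma_2$. Choose partitions for all of them with frequency less than $D$.

Let $H_i^0$ be the union of the partitions belonging to $\phi_i$, and let $M_1^0,M_2^0$ be given by Lemma \ref{lem:sink}. These sets have frequency less than $D+2/N$. So do small compact neighbourhoods of them. Let $H_i$ be such a neighbourhood of $H_i^0$, and let $v_j$ equal $1$ on $M_j^0$ and be supported in such a neighbourhood.

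For the triple $(S_i,A,B)$ with index $n$, whose partition has sides $O,O'$, choose a continuous $\chi_{i,n}:S_i\to[0,1]$ equal to $1$ on $A\cup(O\setminus\operatorname{int}H_i)$ and to $0$ on $B\cup(O'\setminus\operatorname{int}H_i)$. These two sets are closed and disjoint. Put $\tilde\phi_i=\zeta(n_0+\sum_n\chi_{i,n})$.
\end{proof}

The next lemma describes a reservoir which is filled at rate $u$ and loses the fraction $v$ of its content at each visit to $\Sigma$.

\begin{Lemma}\label{lem:res}
Let $\Sigma$ be a transversal, let $v\in C_c(\Sigma,[0,1])$ have $\{v=1\}$ $R$-dense, and let $u\in C(X,\R)$. Put
$$r[u,v](x)=r(x)=\int_{-R}^0u_x(s)\prod_{s<t<0}(1-v_x(t))\,ds,$$
the product being over visits to $\Sigma$. The restrictions of $r$ to $\Sigma$ and to $X\setminus\ov\Sigma$ are continuous, and for $t<t'$,
\begin{equation}\label{eq:res}
r_x(t')-r_x(t)=\int_t^{t'}u_x(s)\,ds-\sum_{[t,t')}(vr)_x.
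\end{equation}
\end{Lemma}
\begin{proof}
The product vanishes for $s\le-R$, so we may integrate from $-\infty$. Hence $r_x$ is left-continuous, has derivative $u_x$ between visits, and is multiplied by $1-v$ at each visit. This gives \eqref{eq:res}. On either of the two sets, locally there are no visits in a fixed interval $[-\xi,0)$. The earlier visits with $v>0$ move continuously, and continuity follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Write $\nu=(\Sigma_0,w,\alpha,\beta)$. Choose $D>\dim(X,\R)$, $\theta>0$ and $\rho_1$ with $\fr(\supp w)<\rho_1<\rho$ such that
\begin{equation}\label{eq:margin}
\rho_1+\rho_0-(1+\theta)(D+2/N)>9/N.
\end{equation}

\emph{Step 1: the transversals and the rounding.}
By Lemma \ref{lem:trans} there is a transversal $\Sigma_1$ meeting every orbit with $\ov{\Sigma_1}\cap\ov{\Sigma_0}=\emptyset$. Let $J\ge\rho R(\Sigma_1)$ be an integer. For small $\xi>0$ the pieces of
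$$\Sigma=\Sigma_0\cup T_\xi\Sigma_1\cup\dots\cup T_{J\xi}\Sigma_1$$
have disjoint closures, so $\Sigma$ is a transversal. Extend $w,\alpha,\beta$ by zero to $\ov\Sigma$.

Let $\epsilon\in(0,1/3)$ be small, and in particular less than a tenth of the gap of $\ov\Sigma$. Take a transversal $\Sigma_2$ with $\ov{\Sigma_2}\cap\ov\Sigma=\emptyset$ and a function $v_0\in C_c(\Sigma_2,[0,1])$ such that $\{v_0=1\}$ is $\epsilon$-dense. Put $r_0=r[1,v_0]$, so that $0\le r_0\le\epsilon$, and put $\lambda=v_0r_0\in C_c(\Sigma_2)$.

Next choose $\zeta>0$ smaller than $\epsilon$, than $1-\|\alpha\|_\infty$ and $1-\|\beta\|_\infty$, and than $c/3$, where $c$ is as in \eqref{eq:adm}. We also require
\begin{equation}\label{eq:zeta}
\zeta\max_x\#_{\ov{\Sigma_2}}\big(x,[0,R(\Sigma_2)+2]\big)\le\epsilon.
\end{equation}
Apply Lemma \ref{lem:round} to $w,\alpha,\beta$ on $\ov\Sigma$ and to $\lambda$ on $\ov{\Sigma_2}$. We obtain $\tilde w,\tilde\alpha,\tilde\beta,\tilde\lambda$ and $v_1,v_2$, with
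\begin{equation}\label{eq:bad}
\fr(H_w,H_\alpha,H_\beta,H_\lambda,M_1,M_2)<D+2/N.
\end{equation}
The functions $\tilde w$ and $\tilde\lambda$ are nonnegative and vanish wherever $w$ and $\lambda$ do.

\emph{Step 2: the weights.}
We add small impulses to bring the density up to nearly $\rho_1$. Let $\chi=\min\{1,2\tilde w/\zeta\}$ on $\Sigma_0$. Choose $L_0$ such that no closed interval of length $L_0$ contains more than $\rho_1L_0$ visits to $\supp w$. Let $\kappa$ be the convolution of $L_0^{-1}1_{[0,L_0]}$ with a probability density in $C_c(\R)$. Then $u_1(x)=\rho_1-\sum_\R\kappa\,\chi_x$ is continuous, with values in $[0,\rho_1]$.

Put $\mu=v_1\cdot r[u_1,v_1]\in C_c(\Sigma_1)$. Then $0\le\mu\le J$, and \eqref{eq:res} gives
\begin{equation}\label{eq:mass}
\sum_I\chi_x+\sum_I\mu_x=\rho_1|I|+O(1).
\end{equation}
Define $q\in C_c(\Sigma)$ by $q=(\tilde w-\zeta/2)^+$ on $\Sigma_0$ and
$$q(T_{l\xi}z)=\frac\zeta2\min\Big\{1,\frac{(\mu(z)-l)^+}\theta\Big\}\qquad(z\in\Sigma_1,\ 1\le l\le J).$$
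We have $\chi=1$ on $\Sigma_0\cap\supp q$, and $T_{l\xi}z\in\supp q$ forces $l\le\mu(z)$. So $\fr(\supp q)\le\rho_1$ by \eqref{eq:mass}. Also $|q-w|\le2\zeta$, and $q\ge c/2$ where $w\ge c$.

Let $F=\{\zeta/2,3\zeta/2,\dots\}\cap[0,\|q\|_\infty]$, a finite set. At a point of $\Sigma_0\setminus H_w$ with $\chi>0$ we have $q\in F$. For $z\in\Sigma_1$ we have $q(T_{l\xi}z)\in F$ whenever $1\le l\le\mu(z)-\theta$, which holds for at least $\mu(z)-1-\theta$ values of $l$. Since $\mu=0$ outside $M_1$, \eqref{eq:mass} yields
\begin{equation}\label{eq:solid}
\#_{\{q\in F\}}(x,I)\ge\rho_1|I|-\#_{H_w}(x,I)-(1+\theta)\#_{M_1}(x,I)-O(1).
\end{equation}

\emph{Step 3: the positions.}
Let $\kappa_2\in C_c(\R)$ be a probability density supported so close to $0$ that every point of its support has modulus less than $1$ and less than the gap of $\ov\Sigma\cup\ov{\Sigma_2}$. Put
$$u_2(x)=\sum_\R\kappa_2\,(\tilde\lambda-\lambda)_x,\qquad r_2=r[u_2,v_2],\qquad\sigma=r_2-r_0.$$
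By \eqref{eq:zeta}, $|r_2|\le\epsilon$. So $\sigma$ is continuous on $\ov\Sigma$ and $|\sigma|\le2\epsilon$.

Let $t<t'$ be visits of $x$ to $\Sigma$. The integral of $(u_2)_x$ over $[t,t']$ equals $\sum_{(t,t')}(\tilde\lambda-\lambda)_x$. Applying \eqref{eq:res} to $r_0$ and $r_2$ we obtain
$$(t'+\sigma_x(t'))-(t+\sigma_x(t))=\sum_{(t,t')}\tilde\lambda_x-\sum_{(t,t')}(v_2r_2)_x.$$
Therefore
\begin{equation}\label{eq:gap}
(t'+\sigma_x(t'))-(t+\sigma_x(t))\in\zeta\Z\quad\text{if }\#_{H_\lambda\cup M_2}(x,(t,t'))=0.
\end{equation}

\emph{Step 4: the new train.}
Take $\eta\in(0,\epsilon)$ so small that $4\eta\|G\|_\infty<\zeta$ and $2\eta\|G'\|_\infty<\zeta$, and that $2\eta\|G'\|_\infty$ is less than every nonzero difference between logarithms of elements of $F$. For $z\in\ov\Sigma$ the equation
$$\tau=\sigma(z)+\eta G(T_\tau z)$$
has a unique solution $\tau(z)$, by the contraction principle. It is continuous in $z$, and $|\tau(z)|\le3\epsilon$. Hence $\Theta(z)=T_{\tau(z)}z$ is a homeomorphism of $\Sigma$ onto a transversal $\Sigma'$, and it preserves the order of visits. Define $\nu'=(\Sigma',w',\alpha',\beta')$ by
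$$w'=(q\circ\Theta^{-1})e^{\eta G'},\qquad\alpha'=\tilde\alpha\circ\Theta^{-1}+\eta G',\qquad\beta'=\tilde\beta\circ\Theta^{-1}+\eta G'.$$
For small $\eta$ the last two functions take values in $(-1,1)$. If $\rho_0=0$ and $\nu$ is real, put $\alpha'=\beta'=0$ instead.

By Step 2, $\nu'$ is admissible. The mass and the position attached to each visit to $\Sigma$ have changed by $O(\epsilon)$. Thus $\|f^{\nu'}-f^\nu\|_\infty\le C\epsilon$, where $C$ depends only on $\nu$, $\Sigma$, $G$ and $k$. All of these were fixed before $\epsilon$, so we may assume $C\epsilon<\delta$.

\emph{Step 5: counting zeros.}
Suppose that $\nu'_x=\nu'_y$, and put $h=G_x-G_y$. Let $\tau_1<\dots<\tau_n$ be those real parts of the common atoms that lie in $[-L,L]$. The functions $w',\alpha',\beta'$ take the same values at $T_{\tau_j}x$ and at $T_{\tau_j}y$. Each $\tau_j$ comes from a visit $t_j$ of $x$ and a visit $t_j^*$ of $y$ to $\{q>0\}$, with
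\begin{equation}\label{eq:tau}
\tau_j=t_j+\sigma_x(t_j)+\eta G_x(\tau_j)=t_j^*+\sigma_y(t_j^*)+\eta G_y(\tau_j).
\end{equation}
For a section $H$, write $[H]=\#_H(x,I)+\#_H(y,I)$, where $I=[-L-1,L+1]$. We find zeros of $h'$ in three ways.

(a) If $q_x(t_j)$ and $q_y(t_j^*)$ both lie in $F$, the difference of their logarithms is $-\eta h'(\tau_j)$. By the choice of $\eta$, $h'(\tau_j)=0$. By \eqref{eq:solid} and inclusion--exclusion, the number of such $j$ is at least
$$4L\rho_1-[H_w]-(1+\theta)[M_1]-n-O(1).$$

(b) Suppose that \eqref{eq:gap} applies to $(t_j,t_{j+1})$ for $x$ and to $(t_j^*,t_{j+1}^*)$ for $y$. By \eqref{eq:tau}, $\eta(h(\tau_{j+1})-h(\tau_j))\in\zeta\Z$. Its modulus is less than $\zeta$, so it is zero, and $h'$ has a zero in $(\tau_j,\tau_{j+1})$. The number of such $j$ is at least
$$n-1-[H_\lambda]-[M_2].$$
These zeros are distinct from those in (a).

(c) If neither $T_{t_j}x$ nor $T_{t_j^*}y$ lies in $H_\alpha$, then $\eta h'(\tau_j)\in\zeta\Z$, so $h'(\tau_j)=0$. This gives at least $n-[H_\alpha]$ zeros. Likewise $\beta'$ gives at least $n-[H_\beta]$ zeros. By admissibility, $n\ge2L\rho_0-O(1)$. In the real case we omit (c).

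Let $Z$ be the number of zeros of $h'$ in $[-L,L]$. Adding these estimates and using \eqref{eq:bad} and \eqref{eq:margin}, we get in both cases
$$3Z\ge4L\big(\rho_1+\rho_0-(1+\theta)(D+2/N)\big)-O(1)\ge36L/N-O(1).$$
Since $h'\in V[-1/N,1/N]$ and $L$ is arbitrary, Lemma \ref{lem:jensen} forces $h'\equiv0$. In particular $G'(x)=G'(y)$.
\end{proof}

\section{Finite-dimensional flows}\label{sec:fin}
We now allow fixed points and arbitrary periods. Let $\mathcal A$ be the separable Banach space of $f\in C(X,\R)$ with $f_x\in V^\R[-a,a]$ for all $x$. The following is the corrected form of Conjecture \ref{conj} in finite dimension. For the corresponding result on $\Z$-actions see \cite{GQS}.

\begin{Theorem}\label{thm:fin}
Suppose that $\dim X<\infty$ and $\dim\{p\le r\}<ar$ for all $r>0$. Then $x\mapsto f_x$ is injective for a residual set of $f\in\mathcal A$. In particular $(X,\R)$ embeds in $B_1(V^\R[-a,a])$.
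\end{Theorem}

The bound $ar$ cannot be replaced by $ar+\epsilon$ for any $\epsilon>0$: take $p$ close to $3/a$ in Proposition \ref{prop:hopf}.

We use two standard facts about compact metric spaces $A,A'$. Both follow by approximating through polyhedra and translating.
\begin{enumerate}
\item[(G1)] If $\dim A+\dim A'<m$, then pairs of maps $A\to\R^m$, $A'\to\R^m$ with disjoint images are dense.
\item[(G2)] If $\dim A+l<m$, then a generic map $A\to\R^m$ misses a given smooth image of an open subset of $\R^l$.
\end{enumerate}

The hypothesis implies that the fixed set has dimension at most $0$ and that no period lies in $(0,1/a]$. For $n\ge1$ put $Q_n=Y_n=\{n/a<p\le(n+1)/a\}$. Put also $Q_\infty=\{p=\infty\}$ and $Y_\infty=X$.

Let $n$ be finite. Since the sets $\{p\le r\}$ are closed, $Q_n$ is locally compact. If $x_j\to x$ in $Q_n$, any limit point of $p(x_j)$ is a multiple of $p(x)$ smaller than $2p(x)$. So $p$ is continuous on $Q_n$. We have $\dim Q_n\le n$. Since $\dim(A\times[0,1])=\dim A+1$ for compact $A$ \cite{H}, every section in $Q_n$ has dimension at most $n-1$.

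\begin{Lemma}\label{lem:onto}
Let $1\le n\le\infty$ and $\xi>0$, and let $x_i$ be one or two points of $Q_n$ on distinct orbits. Let $t_1,\dots,t_m$ be continuous real functions on $Y_n$, constant if $n=\infty$, where $m\le2n+1$. Suppose that for each $i$ the points $T_{t_j(x_i)}x_i$ are distinct. Then there are neighbourhoods $U_i$ of $x_i$ in $Y_n$ such that, for all sections $A_i\subset U_i$ with gap $\xi$, the sampling operator
$$\mathcal A\to\prod_iC(A_i,\R^m),\qquad f\mapsto\big(z\mapsto(f_z(t_j(z)))_{j\le m}\big),$$
is surjective, and hence open.
\end{Lemma}
\begin{proof}
Put $A=\bigcup_iA_i$ and let $\phi\in C(A,\R^m)$. For a kernel $\kappa$ and $F\in C(X)$ write $(\kappa*F)(x)=\int\kappa(-s)F_x(s)ds$.

Let $n$ be finite. By adding nodes we may assume $m=2n+1$. If the $U_i$ are small, the $t_j(z)$ are distinct modulo $p(z)$, and no orbit meets $A$ twice. Interpolate the values $\phi_j(z)$ by the unique real trigonometric polynomial of period $p(z)$ and degree at most $n$. This defines a continuous function $F$ on the compact set $T_\R A$, which we extend to $X$. Since $n/\min_Ap<a$, there is a real Schwartz kernel $\kappa$ with $\hat\kappa$ supported in $[-a,a]$ and equal to $1$ at all frequencies of these polynomials. Then $\kappa*F\in\mathcal A$ has samples $\phi$.

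Let $n=\infty$. Fix a nonzero real Schwartz kernel $\kappa$ with $\supp\hat\kappa\subset[-a,a]$. Its translates are linearly independent, so there are real $g_j\in C_c(\R)$ with $(\kappa*g_j)(t_l)=\delta_{jl}$. Put $C=\sum_j\|g_j\|_\infty$. Choose $L$ such that $[-L,L]$ contains the supports of the $g_j$ and $C\int_{|s|>L}|\kappa(t_l-s)|ds<1/2$ for all $l$. If the $U_i$ are small, the flow is injective on $[-L,L]\times A$. On the image define $F(T_tz)=\sum_j\phi_j(z)g_j(t)$, and extend $F$ to $X$ with $\|F\|_\infty\le C\|\phi\|_\infty$. The samples of $\kappa*F$ are within $\|\phi\|_\infty/2$ of $\phi$. Iterating gives surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
\emph{Step 1: a generic $f$ separates the fixed points, and $f_x$ has least period $p(x)$ for every $x$.}
Restriction from $\mathcal A$ to the continuous functions on the fixed set is surjective, by extension and convolution. A generic real function on a zero-dimensional compactum is injective. This proves the first claim.

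Let $n$ be finite. If $x\in Q_n$ and $f_x$ has a period smaller than $p(x)$, then it has period $p(x)/j$ for some integer $j\ge2$. Fix $j$ and distinct $s_1,\dots,s_n\in(0,1/j)$, and use the $2n$ nodes $s_lp(z)$ and $(s_l+1/j)p(z)$. If $f_z$ has period $p(z)/j$, its samples lie in a fixed $n$-dimensional subspace of $\R^{2n}$. Countably many sections to which Lemma \ref{lem:onto} applies meet all orbits in $Q_n$, and each has dimension at most $n-1$. By (G2), a generic $f$ avoids the subspace on all of them.

Let $n=\infty$ and fix an integer $R\ge1$. The members of $V^\R[-a,a]$ with a period in $[R,2R]$ are trigonometric polynomials, described smoothly by at most $4aR+2$ parameters. Take $m>\dim X+4aR+2$ constant nodes and argue as before. For a generic $f$, no $f_x$ with $x\in Q_\infty$ has a period in $[R,2R]$, for any $R$. So none is periodic.

\emph{Step 2: separating orbits.}
Suppose that $f^0$ is as in Step 1 and that $f^0_{x_1}=f^0_{x_2}$ with $x_1\ne x_2$. Then $x_1,x_2$ lie on distinct orbits and belong to the same $Q_n$. We shall find a neighbourhood $\mathcal U\times W_1\times W_2$ of $(f^0,x_1,x_2)$ in $\mathcal A\times Y_n\times Y_n$, with $W_i$ compact, such that the relatively closed set
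$$\{f\in\mathcal U:f_{z_1}=f_{z_2}\text{ for some }(z_1,z_2)\in W_1\times W_2\}$$
has empty interior. Countably many such neighbourhoods cover all the triples $(f^0,x_1,x_2)$, so this proves the theorem.

Moving both points by the same time, we may assume that $f^0_{x_i}$ has nonzero derivative at $0$. Let $c=f^0(x_i)$. By Bernstein's inequality there are $\xi>0$, an open set $\mathcal U\ni f^0$ and compact neighbourhoods $U_i$ of $x_i$ in $Y_n$ such that $f_z$ is strictly monotone on $[-\xi,\xi]$ for all $f\in\mathcal U$ and $z\in U_i$.

Put $m=2n$ if $n$ is finite, and $m=2\dim X+1$ otherwise. Shrink the $U_i$ so that Lemma \ref{lem:onto} applies with $m+1$ constant nodes $0=t_0,t_1,\dots,t_m$. Then choose $\xi'<\xi$ and $W_i$, and shrink $\mathcal U$, so that $T_{[-\xi',\xi']}W_i\subset U_i$ and $f_z$ takes the value $c$ in $(-\xi',\xi')$ for all $f\in\mathcal U$ and $z\in W_i$.

Given $f\in\mathcal U$, the sets $A_i=U_i\cap\{f=c\}$ are sections with gap $\xi$, and $\dim A_1+\dim A_2<m$. By Lemma \ref{lem:onto} and (G1) there is a $g\in\mathcal U$, arbitrarily close to $f$, such that $g=c$ on $A_1\cup A_2$ and the vectors $(g_z(t_1),\dots,g_z(t_m))$ for $z\in A_1$ differ from those for $z\in A_2$.

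Suppose that $g_{z_1}=g_{z_2}$ with $z_i\in W_i$. Choose $s_i\in(-\xi',\xi')$ with $T_{s_i}z_i\in A_i$. Then $g_{z_1}(s_1)=c=g_{z_2}(s_2)$, so $s_1=s_2$ by monotonicity. Thus a point of $A_1$ and a point of $A_2$ have the same samples, which is a contradiction.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:fin} leave open their natural common generalization. For complex bands without the marker property, our proof with $\rho_0=0$ gives an embedding of aperiodic flows only when $\dim(X,\R)<(b-a)/2$.

\begin{Problem}\label{prob}
Does every flow with $\dim(X,\R)<a$ and $\dim\{p\le r\}<ar$ for all $r>0$ embed in $B_1(V^\R[-a,a])$? Does every aperiodic flow with $\dim(X,\R)<b-a$ embed in $B_1(V[a,b])$?
\end{Problem}

\end{document}
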